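# The Chromatic Height of Connective Bordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the chromatic height and the Bousfield class of the bordism spectra $MO\langle k\rangle$ at the prime 2. Oriented, spin and string bordism have heights 0, 1 and 2. We prove that the sequence stops there: for every $k\ge 8$, the spectrum $MO\langle k\rangle_{(2)}$ has height 2 and is Bousfield equivalent to $BP\langle 2\rangle$. The main tool is the chromatic Nullstellensatz of Burklund, Schlank and Yuan. The same method shows that the higher connective versions of Lagrangian bordism have height exactly 3.

**Contents.** 1. Introduction. 2. Lubin–Tate points of Thom spectra. 3. The height of $MO\langle k\rangle$. 4. The Bousfield class. 5. Lagrangian bordism.

## 1. Introduction

At the prime 2, the Whitehead tower of the orthogonal group appears to run parallel to the chromatic filtration. Oriented manifolds have fundamental classes in integral homology, spin manifolds in real K-theory, and string manifolds in topological modular forms. The tower converges to framed bordism, which sees every height. One therefore expects the later stages to orient cohomology theories of heights 3, 4, and so on. This paper shows that they do not.

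**Definition 1.1.** Let $MO\langle k\rangle$ be the Thom spectrum of the $(k-1)$-connected cover $BO\langle k\rangle\to BO$. The *height* of an $\mathbb E_\infty$-ring $A$ is the supremum of the integers $n\geq 0$ with $K(n)\otimes A\neq 0$, where $K(n)$ is Morava K-theory at the prime 2. ◁

Thus $MO\langle 2\rangle=MSO$, $MO\langle 4\rangle=MSpin$ and $MO\langle 8\rangle=MString$.

**Theorem A** (Theorem 3.1). *For every $k$ and every $3\le n<\infty$ we have $K(n)\otimes MO\langle k\rangle=0$. Consequently $MO\langle k\rangle$ has height exactly 2 for all $k\ge 8$.*

**Remark 1.2.** Hovey [Hov] studied the periodicity and the Bousfield classes of these spectra, with a view to orienting the higher real K-theories. At odd primes the height is infinite, because of the ring map to $MSO$. At the prime 2, the action of the Steenrod algebra on the Thom class gives an upper bound [BM, Hov]. That bound grows with $k$, and the classical orientations show that it is sharp through $MString$. To our knowledge the height was not known for any $k\ge 9$. The untwisted Morava K-theory of the spaces $BO\langle k\rangle$ is studied in [KLW]. ◁

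### 1.1. The Bousfield class

Theorem A is the missing input for the following description.

**Theorem B** (Theorem 4.1). *For every $k\ge 8$,*
$$\langle MO\langle k\rangle_{(2)}\rangle=\langle K(0)\oplus K(1)\oplus K(2)\oplus H\mathbb F_2\rangle .$$
*If $F$ is a finite 2-local spectrum of type at least 3, then $MO\langle k\rangle\otimes F$ lies in the thick tensor ideal generated by $H\mathbb F_2$.*

The right-hand side is the Bousfield class of $BP\langle 2\rangle$ [Rav84].

### 1.2. A bordism theory of height three

Height 3 does occur in a neighbouring tower. The stable Lagrangian Grassmannian $U/O$ is the fiber of complexification $BO\to BU$. The associated structure on a manifold is a stable trivialization of its complexified normal bundle. It arises in the bordism theory of Lagrangian immersions [Aud].

**Definition 1.3.** Let $ML\langle k\rangle$ be the Thom spectrum of $(U/O)\langle k\rangle\to U/O\to BO$. ◁

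**Theorem C** (Theorem 5.1). *For every $k\ge 6$, the spectrum $ML\langle k\rangle$ has height exactly 3. It admits an $\mathbb E_\infty$-map to the height 3 Lubin–Tate theory of $\overline{\mathbb F}_2$. The bound on $k$ is sharp.*

### 1.3. Applications

By Theorem A, no $MO\langle k\rangle$ admits a ring map, even up to homotopy, to a nonzero $K(n)$-local ring with $n\ge3$. This includes all the higher real K-theories of these heights at the prime 2. We also obtain the following consequences.

**Corollary 1.4.** *For every $k$ and every $3\le n<\infty$ there is a closed $k$-connected smooth manifold which is not $K(n)$-orientable.*

**Corollary 1.5.** *For $k\ge8$, the algebraic K-theory spectrum $\mathrm K(MO\langle k\rangle)$ has height exactly 3.*

Upper bounds for this last height were obtained by Swan induction in [CMNN].

### 1.4. The proof

The idea we take from Burklund, Schlank and Yuan [BSY] is that an $\mathbb E_\infty$-ring with nonzero $K(n)$-homology has a point, that is, an $\mathbb E_\infty$-map to an algebraically closed Lubin–Tate theory. To prove a vanishing theorem it is therefore enough to rule out points.

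Suppose that $MO\langle 2j\rangle$ has a point of height 3. Its restriction to $MU\langle 2j\rangle$ is invariant under complex conjugation. The obstructions to extending this restriction over $MU$ lie in odd homotopy groups of the spectrum of strict units. By [BSY], these groups vanish at odd heights.

We thus get a coordinate $x$ on a formal group of height 3. Invariance says that the $j$-th multiplicative difference of $-[-1](x)/x$ is trivial. Since the formal group has no characters, it follows that $[-1](x)=-x$. In characteristic 2 this forces $[2](x)=0$, a contradiction.

### 1.5. Organization of the paper

Section 2 recalls what we need from [BSY] and draws some consequences for maps out of $ku$. Section 3 proves Theorem A and its corollaries. Sections 4 and 5 prove Theorems B and C, and are independent of each other.

### Conventions

1. The prime is 2 and $\mathbb F=\overline{\mathbb F}_2$. We write $T(n)$ for a telescope of height $n$, with $T(0)=K(0)=H\mathbb Q$.
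2. For $n\geq 1$, $E=E_n$ is the Lubin–Tate theory of a formal group $\Gamma$ of height $n$ over $\mathbb F$. The maximal ideal of $\pi_0E$ is $\mathfrak m$. For a perfect $\mathbb F$-algebra $P$, the corresponding Lubin–Tate theory is $E(P)$.
3. For a spectrum $Z$ we put $Z\langle k\rangle=\tau_{\ge k}Z$. Bott periodicity identifies $ku\langle 2j\rangle$ with $\Sigma^{2j}ku$ and $ko\langle 8j\rangle$ with $\Sigma^{8j}ko$.
4. We write $r$, $c$, $\psi$ and $\beta$ for realification, complexification, complex conjugation and the Bott map. The J-homomorphism is $J\colon ko\to \mathrm{pic}(\mathbb S)$.
5. Abelian groups are identified with their Eilenberg–Mac Lane spectra.

## 2. Lubin–Tate points of Thom spectra

This section collects the facts about $\mathrm{gl}_1E$ that are used in the proof of Theorem A.

### 2.1. Recollections

**Recollection 2.1** ([ABGHR]). Let $Z$ be a connected spectrum and $f\colon Z\to\mathrm{pic}(\mathbb S)$ a map, with Thom spectrum $Mf$. Then $\mathbb E_\infty$-maps $Mf\to E$ correspond to nullhomotopies of the induced map $f_E\colon Z\to\Sigma\,\mathrm{gl}_1E$.

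When such maps exist, their homotopy classes form a torsor under $[Z,\mathrm{gl}_1E]$, naturally in $Z$. Let $d$ be the difference of two of them, let $Y$ be a space, and let $\xi\in Z^0(Y)$. Then $d(\xi)\in E^0(Y)^\times$ is the ratio of the two Thom classes of $\xi$. ◁

**Theorem 2.2** (Burklund–Schlank–Yuan). *Let $E=E_n$.*

1. *A map $Z\to\Sigma\,\mathrm{gl}_1E$ from a connected spectrum is null if and only if its Thom $E$-algebra has nonzero $K(n)$-localization. In particular, $Mf$ admits an $\mathbb E_\infty$-map to $E$ if and only if $K(n)\otimes Mf\ne0$.*
2. *For $i\ge1$, the group $[\Sigma^i\mathbb Z,\mathrm{gl}_1E]$ is $\mathbb Z_2$ if $i=n+1$, and is zero otherwise.*

Part (1) is [BSY, Corollaries 8.12 and 8.13], and part (2) is [BSY, Theorem 8.17]. Both are consequences of the chromatic Nullstellensatz.

**Theorem 2.3** (Hahn [Hah]; see also [BSY, §9]). *If an $\mathbb E_\infty$-ring is $K(n)$-acyclic, then it is $K(m)$-acyclic and $T(m)$-acyclic for all $n\le m<\infty$.*

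### 2.2. Maps out of connective K-theory

Put
$$C_i=[\Sigma^iku,\mathrm{gl}_1E].$$
The cofiber sequence $\Sigma^2ku\xrightarrow{\beta}ku\to\mathbb Z$ gives exact sequences
$$C_i\xrightarrow{\ \beta^*\ }C_{i+2}\longrightarrow[\Sigma^{i-1}\mathbb Z,\mathrm{gl}_1E].\tag{2.1}$$
For $i=2j$, the map $\beta^*$ is restriction from $ku\langle 2j\rangle$ to $ku\langle 2j+2\rangle$.

**Lemma 2.4.**

1. *If $n$ is odd, then $\beta^*\colon C_{2j}\to C_{2j+2}$ is surjective for all $j\ge1$.*
2. *If $n\ge2$, then $C_3=C_5=0$.*
3. *If $n$ is even, then $C_i=0$ for all odd $i\ge3$.*

*Proof.* An element of $C_3$ is a map $ku\langle4\rangle\to\Sigma\,\mathrm{gl}_1E$. The space $BSU$ has only even cells. So the Thom $E$-algebra of this map is a free $E$-module of positive rank, and its $K(n)$-localization is nonzero. Theorem 2.2(1) gives $C_3=0$.

The remaining claims follow from (2.1). In each case the right-hand group vanishes by Theorem 2.2(2). ∎

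**Construction 2.5.** Let $V$ be the multiplicative group of functions on $\Gamma$ with value 1 at the origin. A coordinate $x$ identifies $V$ with $1+x\mathbb F[\![x]\!]$. For $g\in V$ put $\bar g(x)=g([-1](x))$.

Let $\mathcal L$ be the universal line bundle on $\mathbb{CP}^\infty$. Define a homomorphism
$$\rho\colon C_2=[ku\langle2\rangle,\mathrm{gl}_1E]\longrightarrow V,\qquad \rho(f)=f(\mathcal L-1)\bmod\mathfrak m .$$
If $\psi$ denotes the conjugation on the cover $ku\langle 2\rangle$, then $\rho(f\psi)=\overline{\rho(f)}$. ◁

**Lemma 2.6.** *Let $n\ge2$. If $f\in C_2$ vanishes on $ku\langle2j\rangle$ for some $j\geq 1$, then $\rho(f)=1$.*

*Proof.* Consider the class $\xi_i=(\mathcal L_1-1)\cdots(\mathcal L_i-1)$ on $(\mathbb{CP}^\infty)^i$. Let $g_i\in\mathbb F[\![x_1,\dots,x_i]\!]$ be the reduction of $f(\xi_i)$. Then $g_1=\rho(f)$. Since $\xi_j$ lifts to $ku\langle2j\rangle$, we have $g_j=1$.

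Suppose that $g_{i+1}=1$ for some $i\ge1$. The identity
$$\mathcal L\mathcal L'-1=(\mathcal L-1)+(\mathcal L'-1)+(\mathcal L-1)(\mathcal L'-1)$$
gives
$$g_i(x+_\Gamma x',x_2,\dots,x_i)=g_i(x,x_2,\dots,x_i)\,g_i(x',x_2,\dots,x_i).$$
So $g_i$ defines a homomorphism $\Gamma\to\widehat{\mathbb G}_m$ over the fraction field of $\mathbb F[\![x_2,\dots,x_i]\!]$. These formal groups have different heights, so $g_i=1$. Descending induction gives $g_1=1$. ∎

## 3. The height of $MO\langle k\rangle$

We can now prove the main theorem.

**Theorem 3.1.** *For every $k$ and every $3\le n<\infty$, the spectrum $MO\langle k\rangle$ is $K(n)$-acyclic and $T(n)$-acyclic. For $k\ge8$ and $n\le 2$ it is not $K(n)$-acyclic.*

### 3.1. Conjugation-invariant orientations

Let $MU\langle2j\rangle$ be the Thom spectrum of the restriction of $Jr$ to $ku\langle2j\rangle$.

**Lemma 3.2.** *If $n$ is odd, then every $\mathbb E_\infty$-map $MU\langle2j\rangle\to E_n$ extends, up to homotopy, to an $\mathbb E_\infty$-map $MU\to E_n$.*

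*Proof.* By Theorem 2.2(1), some $\mathbb E_\infty$-map $MU\to E_n$ exists. Restriction to $MU\langle 2j\rangle$ is therefore a map from a $C_2$-torsor to a $C_{2j}$-torsor. It is surjective by Lemma 2.4(1). ∎

A complex vector space and its conjugate have the same underlying real vector space, compatibly with direct sums. This gives a homotopy $r\psi\simeq r$ of maps of spectra.

Passing to connective covers and Thom spectra, we get compatible $\mathbb E_\infty$-automorphisms $\kappa$ of the spectra $MU\langle2j\rangle$. The map $MU\langle2j\rangle\to MO\langle2j\rangle$ is homotopic to its composite with $\kappa$. On $MU$, the map $\kappa$ is the usual conjugation, which carries the orientation $x$ to $-[-1](x)$.

**Lemma 3.3.** *Let $n\ge2$ and let $\phi\colon MU\to E_n$ be an $\mathbb E_\infty$-map. Then for every $j\ge1$, the restrictions of $\phi$ and $\phi\kappa$ to $MU\langle2j\rangle$ are not homotopic as $\mathbb E_\infty$-maps.*

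*Proof.* Let $d\in C_2$ be the difference between $\phi\kappa$ and $\phi$. Let $x$ be the coordinate given by $\phi$, moved to degree zero by a unit. By Recollection 2.1,
$$d(\mathcal L-1)=\frac{-[-1](x)}{x}.$$
Suppose that the two restrictions are homotopic. Then $d$ vanishes on $ku\langle2j\rangle$, so $\rho(d)=1$ by Lemma 2.6. Hence $[-1](x)=-x=x$ on $\Gamma$. It follows that
$$[2](x)=x+_\Gamma[-1](x)=0,$$
which is impossible because $\Gamma$ has finite height. ∎

*Proof of Theorem 3.1.* Choose $j\geq 1$ with $2j\ge k$. Suppose that $K(3)\otimes MO\langle2j\rangle\ne0$. By Theorem 2.2(1) there is an $\mathbb E_\infty$-map $MO\langle2j\rangle\to E_3$. Its restriction to $MU\langle2j\rangle$ is invariant under $\kappa$, and it extends over $MU$ by Lemma 3.2. This contradicts Lemma 3.3.

So $MO\langle2j\rangle$ is $K(3)$-acyclic, and hence so is the $MO\langle2j\rangle$-algebra $MO\langle k\rangle$. The first claim now follows from Theorem 2.3.

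For the second claim, use the ring map $MO\langle k\rangle\to MString\to tmf$ of [AHR]. The target is not $K(n)$-acyclic for $n\le2$. ∎

**Remark 3.4.** The proof explains the two exceptional positive heights. At height 1, Lemma 2.6 fails, because $-[-1](x)/x$ can be a nontrivial character. This happens for the Todd orientation. At height 2, Lemma 3.2 fails, because $[\Sigma^3\mathbb Z,\mathrm{gl}_1E_2]\ne0$. Compare the Weil pairing attached to an $MU\langle6\rangle$-orientation in [AS]. ◁

### 3.2. Consequences

*Proof of Corollary 1.4.* By Theorem 3.1, the bottom cell of $MO\langle k+1\rangle$ is zero in $K(n)$-homology. The same then holds in the Thom spectrum $Y^\xi$ of some finite $k$-connected skeleton $Y$ of $BO\langle k+1\rangle$.

Choose a compact manifold $W\simeq Y$ with stable normal bundle $\xi$, namely a disc bundle over a regular neighbourhood of $Y$. If $\dim W$ is large, then $\partial W$ is $k$-connected and $Y\to W$ lifts to $\partial W$.

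A $K(n)$-orientation of $\partial W$ is a Thom class for its normal bundle. Its pullback to $Y^\xi$ would pair nontrivially with the bottom cell, which is impossible. ∎

*Proof of Corollary 1.5.* By [BSY, Theorem 9.11], algebraic K-theory raises the height of an $\mathbb E_\infty$-ring of nonnegative height by exactly one. ∎

## 4. The Bousfield class

Fix $k\ge8$ and put $M=MO\langle k\rangle_{(2)}$. Call a spectrum *$A$-nilpotent* if it lies in the thick tensor ideal generated by $A$.

**Theorem 4.1.** *The spectrum $M\otimes F$ is $H\mathbb F_2$-nilpotent for every finite 2-local $F$ of type at least 3. Moreover, $M$ is Bousfield equivalent to $K(0)\oplus K(1)\oplus K(2)\oplus H\mathbb F_2$.*

We reduce this to Theorem 3.1 by a Steenrod algebra argument of the kind used in [Hov]. No novelty is claimed for §4.1, which is included for completeness.

### 4.1. Freeness over the Steenrod algebra

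Cohomology has coefficients in $\mathbb F_2$. Let $B_t$ be the sub-Hopf algebra of the Steenrod algebra $\mathcal A$ dual to the quotient $\mathbb F_2[\xi_t]/(\xi_t^{2^t})$ of $\mathcal A_*$. It is exterior on the Milnor elements $P^s_t$ with $s<t$, and its only nonzero primitive is $Q_{t-1}$. We use two classical facts.

- A bounded below $\mathcal A$-module is free if it is free over every $B_t$ [AM].
- A connected $B_t$-module coalgebra with bottom class $u$ is free if $Q_{t-1}u\neq0$. Indeed, the coalgebra map $b\mapsto bu$ is then injective on primitives, hence injective, and [MM, Theorem 4.4] applies.

Cohomology concentrated in even degrees is a module over $\mathcal A'=\mathcal A/(Sq^1)\cong H^*BP$. This Hopf algebra is $\mathcal A$ with its degrees doubled. So both facts also hold for $\mathcal A'$ and the doubles $B_t'$.

**Lemma 4.2** (Mitchell [Mit], J. Smith [Rav92, Appendix C]). *For each $t$ there are nonzero finite 2-local spectra $F_t$ and $X_t$ such that $H^*F_t$ is free over $B_t$, while $X_t$ has even cells and $H^*X_t$ is free over $B_t'$.*

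*Proof.* Modules over $B_t$ are representations of the $t$-th Frobenius kernel $G$ of $\mathbb G_a$. Put $d=2^t$, $Y=\mathbb{RP}^{d}$ and $H=\widetilde H^*Y$. Since $Q_{t-1}$ acts nontrivially on $H$, the group $G$ embeds in the $t$-th Frobenius kernel of $GL(H)$.

The Steinberg module of highest weight $(2^t-1)(d-1,\dots,1,0)$ is projective over that Frobenius kernel [Jan, II.10.2]. It is therefore free over $B_t$. It is a tilting module whose highest weight has distinct parts, so it is a summand of some $H^{\otimes m}$ [BK].

By Schur–Weyl duality, this summand is cut out by an idempotent of $\mathbb F_2[\Sigma_m]$. The idempotent lifts to $\mathbb Z_{(2)}[\Sigma_m]$, because $\mathbb Q$ is a splitting field for $\Sigma_m$. Let $F_t$ be the corresponding summand of $(\Sigma^\infty Y_{(2)})^{\otimes m}$. For $X_t$, use $\mathbb{CP}^d$ in place of $\mathbb{RP}^d$. ∎

**Proposition 4.3.**

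1. *There is a nonzero finite 2-local $F$ such that $M\otimes F$ is a sum of shifts of $H\mathbb F_2$.*
2. *The spectrum $M$ is $BP$-nilpotent.*

*Proof.* (1) On a Thom class $u$ we have $Q_{t-1}u=s\cdot u$, where $s$ is the additive characteristic class equal to $w_1^{2^t-1}$ on line bundles.

Consider the virtual bundle $\prod_{i=1}^t(\ell_i-1)$ on $(\mathbb{RP}^\infty)^t$, and put $a_i=w_1(\ell_i)$. This bundle comes from the smash power, so it lifts to $BO\langle k\rangle$ when $t\ge k$. Its class $s$ is
$$\sum_{S\subseteq\{1,\dots,t\}}\Big(\sum_{i\in S}a_i\Big)^{2^t-1},$$
in which $a_1a_2^2\cdots a_t^{2^{t-1}}$ has coefficient 1. So $H^*M$ is free over $B_t$ for all $t\ge k$.

Put $F=\bigotimes_{t<k}F_t$. Then $H^*(M\otimes F)$ is free over every $B_t$, hence over $\mathcal A$. Since $M\otimes F$ is bounded below and of finite type, it is a sum of shifts of $H\mathbb F_2$.

(2) Choose $j$ with $2j\ge k$. Let $MW$ be the 2-local Thom spectrum of
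$$\Sigma^{2j}MU\to\Sigma^{2j}ku\xrightarrow{r}ko\langle k\rangle,$$
where the first map is the Todd orientation. By [Wil], the homology of $\Omega^\infty\Sigma^{2j}MU$ is torsion-free, even and of finite type. So $MW$ has even cells.

For $t\ge j$, the class $\prod_{i=1}^t(\mathcal L_i-1)$ on $(\mathbb{CP}^\infty)^t$ lifts to $\Sigma^{2j}MU$. The computation in (1), with degrees doubled, shows that $H^*MW$ is free over $B_t'$ for $t\geq j$.

Put $X=\bigotimes_{t<j}X_t$. Then $H^*(MW\otimes X)$ is free over $\mathcal A'$. By evenness a basis lifts to $BP$-cohomology, and so $MW\otimes X$ is a sum of shifts of $BP$. Since $X$ has type 0, the thick subcategory theorem [HS] shows that $MW$ is $BP$-nilpotent. So is the $MW$-module $M$. ∎

### 4.2. Proof of Theorem 4.1

The finite 2-local $F$ for which $M\otimes F$ is $H\mathbb F_2$-nilpotent form a thick subcategory. It is nonzero by Proposition 4.3(1). By [HS], it consists of the spectra of type at least $m$, for some finite $m$.

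Suppose that $m>3$. Choose $F$ of type $m-1$ with a $v_{m-1}$-self map $v$. By Theorem 3.1, $M\otimes F[v^{-1}]=0$. Since $M\otimes F$ is a compact $M$-module, some $M\otimes v^i$ is null. So $M\otimes F$ is a retract of $M\otimes F/v^i$, which is $H\mathbb F_2$-nilpotent. This contradicts the choice of $m$, so $m\le3$.

Now let $F$ have type 3. Recall from [Rav92] that
$$\langle\mathbb S_{(2)}\rangle=\langle T(0)\oplus T(1)\oplus T(2)\oplus F\rangle,\qquad\langle BP\otimes T(n)\rangle=\langle K(n)\rangle .$$
Proposition 4.3(2) gives $\langle M\otimes T(n)\rangle\le\langle K(n)\rangle$, and we have just shown that $\langle M\otimes F\rangle\le\langle H\mathbb F_2\rangle$. This proves one inequality of Bousfield classes.

Conversely, let $K$ be one of $K(0)$, $K(1)$, $K(2)$, $H\mathbb F_2$. Then $M\otimes K$ is a nonzero sum of shifts of $K$, by Theorem 3.1 or the Thom isomorphism. Hence $\langle M\rangle\ge\langle K\rangle$. ∎

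## 5. Lagrangian bordism

This section is based on Wood's cofiber sequence
$$\Sigma ko\xrightarrow{\eta}ko\xrightarrow{c}ku\xrightarrow{\partial}\Sigma^2ko,\qquad \partial\beta=\pm\Sigma^2r .$$
It identifies $ML\langle k\rangle$ with the Thom spectrum of the restriction of $J\eta$ to $(\Sigma ko)\langle k\rangle$.

**Theorem 5.1.**

1. *$K(n)\otimes ML\langle k\rangle=0$ for all $k$ and all $4\le n<\infty$.*
2. *There is an $\mathbb E_\infty$-map $ML\langle k\rangle\to E_3$ if and only if $k\ge6$.*

Put $R_i=[\Sigma^iko,\mathrm{gl}_1E]$. Wood's sequence gives an exact sequence
$$R_{i+1}\xrightarrow{\eta}R_{i+2}\xrightarrow{\partial^*}C_i\xrightarrow{c^*}R_i\xrightarrow{\eta}R_{i+1}.\tag{5.1}$$
For $j\geq 1$, let $o_j\in R_{8j-1}$ be the restriction of $J_E$ to $ko\langle8j\rangle$. By Theorems 3.1 and 2.2(1), $o_j\ne0$ whenever $n\ge3$.

*Proof of Theorem 5.1(1).* Take $n=4$. By Lemma 2.4(3), $C_{8j-1}=0$. So $\eta$ is injective on $R_{8j-1}$, and $\eta\,o_j\ne0$.

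By Theorem 2.2(1), $ML\langle8j+1\rangle$ is $K(4)$-acyclic for every $j\geq 1$. Each $ML\langle k\rangle$ is an algebra over one of these rings, and Theorem 2.3 finishes the proof. ∎

For (2) we show that at height 3 the group $R_7$ has order 2 and is killed by $\eta$.

### 5.1. The group $C_2$

We need three more results of [BSY].

**Recollection 5.2.** Let $A$ be a $K(n)$-local $\mathbb E_\infty$-$E$-algebra, and let $\mathbb F'\supseteq\mathbb F$ be an algebraically closed field.

1. Reduction modulo $\mathfrak m$ is a bijection from the $\pi_0E$-algebra maps $\pi_0A\to\pi_0E(\mathbb F')$ that respect power operations to the $\mathbb F$-algebra maps $\pi_0A/\mathfrak m\to\mathbb F'$ [BSY, Theorem 3.4].
2. There is a perfect $\mathbb F$-algebra $P$ and a map of $E$-algebras $A\to E(P)$ which detects tensor-nilpotence of maps between compact $K(n)$-local $A$-modules [BSY, Theorems 5.1 and 5.8]. In particular, base change along it kills no nonzero compact module.
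3. The map $\mathrm{gl}_1E\to\mathrm{gl}_1E(\mathbb F')$ has a retraction [BSY, Theorem 8.1]. ◁

The next lemma has an $\mathbb H_\infty$ counterpart in [And, Zhu, Rez]. For heights at most 2, compare [Bal, Sen].

**Lemma 5.3.** *The map $\rho\colon C_2\to V$ is an isomorphism.*

*Proof.* Let $A=L_{K(n)}(E\otimes\Sigma^\infty_+BU)$. Then $\pi_0A$ is the $\mathfrak m$-adic completion of $\pi_0E[b_1,b_2,\dots]$, where $b_i$ is dual to $x^i$. An element $f\in C_2$ is an $E$-algebra map $A\to E$, and $\rho(f)$ is the reduction of $1+\sum f(b_i)x^i$.

*Injectivity.* Suppose that $\rho(f)=1$. By Recollection 5.2(1), $f$ agrees with the augmentation on $\pi_0A$. So $f(\mathcal L-1)=1$ in $E^0(\mathbb{CP}^\infty)$.

The map $\Sigma f$ classifies a local system of $E$-modules on $B(BU)\simeq SU$. By the previous paragraph, it is trivial on $\Sigma\mathbb{CP}^\infty$. It is classified by an H-map, so it is also trivial on each product $(\Sigma\mathbb{CP}^\infty)^m\to SU$.

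These maps are jointly surjective on integral homology, and the Atiyah–Hirzebruch spectral sequences for the $E$-homology of their sources collapse. Hence the twisted spectral sequence for $SU$ collapses too. The Thom $E$-algebra of $\Sigma f$ is therefore free of positive rank, and $f=0$ by Theorem 2.2(1).

*Surjectivity.* Let $g=1+\sum g_ix^i\in V$, and lift each $g_i$ to $\tilde g_i\in\pi_0E$. For each $m$, the Koszul module
$$A/(2,u_1,\dots,u_{n-1},\,b_1-\tilde g_1,\dots,b_m-\tilde g_m)$$
is compact and nonzero. It remains nonzero over the ring $E(P)$ of Recollection 5.2(2). So the images of the elements $b_i-g_i$ generate a proper ideal of $P$.

Choose a map from $P$ to an algebraically closed field $\mathbb F'$ that kills this ideal. We obtain a map $f'\colon ku\langle2\rangle\to\mathrm{gl}_1E(\mathbb F')$ such that $f'(\mathcal L-1)$ reduces to $g$.

The coefficients of $g$ lie in $\mathbb F$. By Recollection 5.2(1), the induced map $\pi_0A\to\pi_0E(\mathbb F')$ therefore factors through $\pi_0E$. Thus $f'(\mathcal L-1)$ is the image of a unit $\tilde g\in E^0(\mathbb{CP}^\infty)$ lifting $g$. Composing $f'$ with the retraction of Recollection 5.2(3) gives $f\in C_2$ with $f(\mathcal L-1)=\tilde g$. ∎

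### 5.2. The obstruction group at height three

From now on $n=3$. The maps
$$C_2\xrightarrow{\beta^*}C_4\xrightarrow{\beta^*}C_6\tag{5.2}$$
are surjective by Lemma 2.4(1). Their composite is injective by Lemmas 2.6 and 5.3. So both are isomorphisms, and we use them to identify all three groups with $V$.

**Proposition 5.4.** *The group $R_7$ has order at most 2.*

*Proof.* Put $\theta=\partial^*c^*\colon C_{i+2}\to C_i$ and
$$H=\ker(\theta\colon C_4\to C_2)\,/\,\mathrm{im}(\theta\colon C_6\to C_4).$$

We first bound $H$. We have $cr=1+\psi$, and $\psi$ anticommutes with $\beta$. So, up to inversion in $V$, the map $\theta$ is $g\mapsto g\bar g$ on $C_4$ and $g\mapsto g/\bar g$ on $C_6$.

The involution $[-1]$ acts nontrivially on the field $\mathbb F(\!(x)\!)$. By Hilbert's Theorem 90, any $g\in V$ with $g\bar g=1$ equals $h/\bar h$ for some $h\in\mathbb F(\!(x)\!)^\times$. We may multiply $h$ by constants and by powers of the invariant element $x\bar x$, and so assume that $h\in V$ or $h\in xV$. Hence $|H|\le2$.

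Next we embed $R_7$ in $H$. Since $C_5=0$, the sequence (5.1) shows that $\eta$ induces an isomorphism $R_6/c^*C_6\cong R_7$. Since $c^*\partial^*=0$, the map $\partial^*$ induces a homomorphism $R_6/c^*C_6\to H$.

To see that it is injective, let $y\in R_6$ satisfy $\partial^*y=\partial^*c^*z$ for some $z\in C_6$. Then $y-c^*z\in\eta R_5$. Since $C_3=0$, we have $R_5=\eta R_4$. Therefore
$$\eta y=\eta(y-c^*z)\in\eta^3R_4 .$$
This group is zero because $\eta^3=0$ in $\pi_*ko$. So $y\in c^*C_6$. ∎

### 5.3. A nonzero class

Let $\gamma\colon\Sigma^4\mathbb Z\to\mathrm{gl}_1E$ be a generator of the group $\mathbb Z_2$ of Theorem 2.2(2). Let $\lambda\colon ko\langle4\rangle\to\Sigma^4\mathbb Z$ be the bottom Postnikov section. On $BSpin$ it represents $\pm p_1/2$, which reduces to $w_4$ modulo 2.

**Proposition 5.5.** *The composite $\gamma\lambda\colon ko\langle4\rangle\to\mathrm{gl}_1E$ is nonzero, and its restriction along $r\colon ku\langle4\rangle\to ko\langle4\rangle$ is zero.*

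*Proof.* The element $\gamma\lambda r\in C_4$ vanishes on $ku\langle6\rangle$, so it is zero by (5.2).

Since $r$ is an isomorphism on $\pi_4$, the map $\lambda r$ is the bottom Postnikov section of $ku\langle4\rangle$, up to sign. Evaluating on $(\mathcal L-1)(\mathcal L'-1)$, we find that
$$\gamma(yy')=1\quad\text{for every space }Y\text{ and all }y,y'\in H^2(Y;\mathbb Z).\tag{5.3}$$

Now let $Y=B(\mathbb Z/2)^3$, with degree one generators $a_1,a_2,a_3$. The real regular representation $\xi$ has $w_1=w_2=0$, and $w_4(\xi)$ is the Dickson invariant
$$\sum_i a_i^4+\sum_{i<j}a_i^2a_j^2+a_1a_2a_3(a_1+a_2+a_3).$$
Let $\delta$ be the integral Bockstein and put $y_i=\delta a_i$. Reduction modulo 2 is injective on $H^4(Y;\mathbb Z)$. Hence
$$\lambda(\xi)=\sum_{i\le j}y_iy_j+\delta(a_1a_2a_3).$$
By (5.3), it remains to show that $\gamma\delta(a_1a_2a_3)\ne1$.

The map $\gamma\delta\colon\Sigma^3\mathbb F_2\to\mathrm{gl}_1E$ is nonzero, because $\gamma$ is not divisible by 2. It therefore defines an $E$-algebra map
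$$D=L_{K(3)}(E\otimes\Sigma^\infty_+K(\mathbb F_2,3))\to E$$
that is not homotopic to the augmentation.

We now use the calculation of Ravenel and Wilson [RW], in the form proved at all primes in [HL, §2 and Theorem 5.3.26]. It says that $D\simeq E\times E$, and that $\pi_0D/\mathfrak m$ is generated as an algebra by the image of the homology of $Y$ under $a_1a_2a_3$.

The two maps $D\to E$ are thus the two projections. They differ on $\pi_0D/\mathfrak m$, and hence on the homology of $Y$. So $\gamma\delta(a_1a_2a_3)\neq1$. ∎

*Proof of Theorem 5.1(2).* Consider the cofiber sequence $KU\xrightarrow{r}KO\xrightarrow{\eta}\Sigma^{-1}KO$. The map $r$ is an isomorphism on $\pi_4$, and $\pi_iKO=0$ for $5\le i\le7$. Passing to 4-connective covers therefore gives a cofiber sequence
$$ku\langle4\rangle\xrightarrow{r}ko\langle4\rangle\xrightarrow{e}\Sigma^7ko .$$
The restriction of $e$ to $ko\langle8\rangle=\Sigma^8ko$ is $\eta$.

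By Proposition 5.5, $\gamma\lambda=\mu e$ for some nonzero $\mu\in R_7$. Since $\lambda$ vanishes on $ko\langle8\rangle$, we have $\eta\mu=0$. The class $o_1\in R_7$ is also nonzero, so $o_1=\mu$ by Proposition 5.4. Hence $\eta\,o_1=0$.

Since $(\Sigma ko)\langle6\rangle=\Sigma(ko\langle8\rangle)$, this gives an $\mathbb E_\infty$-map $ML\langle6\rangle\to E_3$. It restricts to $ML\langle k\rangle$ for every $k\ge6$.

For sharpness, note that $J_Er$ vanishes on $ku\langle4\rangle$, because $C_3=0$. So the restriction of $J_E$ to $ko\langle4\rangle$ has the form $\nu e$ with $\nu\in R_6$. Restricting further to $ko\langle 8\rangle$ gives $\eta\nu=o_1=\mu$. Therefore
$$\eta\cdot J_E|_{ko\langle4\rangle}=\mu e=\gamma\lambda\ne0 .$$
So $ML\langle5\rangle$ has no $\mathbb E_\infty$-map to $E_3$, and neither has $ML\langle k\rangle$ for $k\le5$. ∎
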